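# AGT Relation for Generalized SU(2) Quivers and Conformal Blocks on Arbitrary Riemann Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alday, Gaiotto and Tachikawa conjectured that the Virasoro conformal block of any pants decomposition of a punctured Riemann surface is the instanton partition function of a generalized SU(2) quiver gauge theory. The existing proofs cover linear and cyclic quivers, which have genus 0 and 1. We prove the relation for every pants decomposition in every genus. The partition function is defined through characters of spaces of sections on moduli spaces of framed bundles. As expected for trifundamental matter, the equality holds after a formal change of couplings and up to a factor independent of the Coulomb parameters. We also obtain a recursion of Zamolodchikov type for both sides.

*Key words:* AGT relation; conformal blocks; Nekrasov partition function; Uhlenbeck space

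## 1 Introduction

**AGT relation.** Conformal blocks come from representation theory, and Nekrasov partition functions [Ne] come from instanton moduli spaces. The relation of Alday, Gaiotto and Tachikawa [AGT] identifies the two. It underlies the explicit formulas of the isomonodromy/CFT correspondence [GIL]. Its $q$-deformation allows Bershtein and Gonin [BG] to read their identity on Whittaker vectors as an identity on Nekrasov functions.

The conjecture of [AGT] concerns an arbitrary punctured Riemann surface cut into pairs of pants. The cutting is encoded by a trivalent graph $\Gamma$. On one side stands the Virasoro conformal block $\mathcal B$ of $\Gamma$. On the other side stands Gaiotto's gauge theory [Ga]. It has a group SU(2) for each edge, a mass for each leg, and a half-hypermultiplet in $\mathbb C^2\otimes\mathbb C^2\otimes\mathbb C^2$ for each vertex.

If every vertex carries a leg, then $\Gamma$ is a chain or a cycle. The matter is then bifundamental, SU(2) can be replaced by U(2), and the partition function is a sum over Young diagrams. For these graphs the conjecture was proved in [AFLT]; see also [FL, HJS, CWZ]. The extensions to other groups [SV, MO, Ng1, BFN] and to the $q$-deformed case [Ng2] do not involve trifundamental matter either.

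To our knowledge, the conjecture has remained open for all other graphs. These include every surface of genus at least two, and already one of the two decompositions of the sphere with six punctures. The closest work is by Hollands, Keller and Song [HKS2], who tested it in low orders by Sp(1)–SO(4) contour integrals.

**Instanton sums.** Let $\mathrm{Bun}^k$ be the moduli space of $\mathrm{SL}_2$-bundles on $\mathbb P^2$ with $c_2=k$, trivialized along the line at infinity. For $d=(d_e)$, the product $\mathrm{Bun}^d=\prod_e\mathrm{Bun}^{d_e}$ over the edges has dimension $4|d|$. Each edge gives a bundle $E_e$, and to each leg we attach the trivial bundle of rank two. The *matter bundle*
$$H=\bigoplus_{v=(e_1,e_2,e_3)}H^1\big(\mathbb P^2,E_{e_1}\otimes E_{e_2}\otimes E_{e_3}(-1)\big)$$
is an orthogonal bundle of rank $8|d|$. The Nekrasov function should be the generating series of equivariant integrals of its Euler (Pfaffian) class.

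These integrals need a prescription for small instantons, and the U(2) prescription is not available for general $\Gamma$. Different prescriptions are expected to differ by a change of couplings and by a factor independent of the Coulomb parameters. This happens already for the sphere with four punctures [HKS1], and for general $\Gamma$ the conjecture is formulated modulo these two operations [HKS2].

For the pure theory, one takes a limit of characters of rings of functions [Ne, NY]. We extend this prescription, which involves no choice of compactification. Let $\Lambda^\pm H$ be the self-dual and anti-self-dual parts of the middle exterior power of $H$. Put
$$\mathcal Z(z)=\sum_d16^{-|d|}z^d\Big(\operatorname{ch}H^0(\mathrm{Bun}^d,\Lambda^+H)-\operatorname{ch}H^0(\mathrm{Bun}^d,\Lambda^-H)\Big).\tag{1.1}$$
The Chern character of $16^{-|d|}(\Lambda^+H-\Lambda^-H)$ begins with the Euler class of $H$. The characters in (1.1) depend on the rotation parameters $\varepsilon_1,\varepsilon_2$ and on a parameter $a_e$ for each edge and leg.

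Multiply all these parameters by $\beta$. We show that the terms of $\log\mathcal Z$ which diverge as $\beta\to0$ do not depend on the $a_e$. The Nekrasov function $Z$ is the limit of $\mathcal Z$ after these terms are removed.

**Main result.** Put $\hbar=\varepsilon_1\varepsilon_2$ and $\varepsilon=\varepsilon_1+\varepsilon_2$. The central charge and the conformal weights are
$$c=1+\frac{6\varepsilon^2}{\hbar},\qquad\Delta_e=\frac{\varepsilon^2/4-a_e^2}{\hbar}.\tag{1.2}$$
We prove in Theorem 6.1 that for every $\Gamma$
$$\prod_ez_e^{\Delta_e}\cdot Z(z)=e^{g(z)/\hbar}\prod_eq_e^{\Delta_e}\cdot\mathcal B(q),\qquad q_e=z_e\,e^{u_e(z)}.\tag{1.3}$$
Here the $u_e$ are power series whose coefficients are rational numbers. The coefficients of $g$ are quadratic forms in $\varepsilon_1$, $\varepsilon_2$ and the masses.

**Example 1.1.** Let $\Gamma$ consist of two vertices joined by edges $1,2,3$, so that the surface is closed of genus two. We have $\mathrm{Bun}^1=\mathbb C^2\times(\mathbb C^2\setminus0)/\{\pm1\}$, and $\Lambda^4H$ is a trivial bundle on it. The coefficient of $z_1$ in $\mathcal Z$ is
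$$\frac{(1+e^\varepsilon)\sinh^2(a_2+a_3)\sinh^2(a_2-a_3)}{(1-e^{\varepsilon_1})(1-e^{\varepsilon_2})(1-e^{\varepsilon+2a_1})(1-e^{\varepsilon-2a_1})}.$$
The two series therefore begin as
$$Z=1+\sum_{\rm cyclic}\frac{(\Delta_2-\Delta_3)^2}{2\Delta_1}z_1+\cdots,\qquad\mathcal B=1+\sum_{\rm cyclic}\frac{(\Delta_1+\Delta_2-\Delta_3)^2}{2\Delta_1}q_1+\cdots.$$
This agrees with (1.3) for $u_1=-\tfrac12z_1+z_2-z_3+\cdots$.

**Admissible series.** Both sides of (1.3) have poles at the degenerate weights, and the residues are proportional to the same series at a shifted weight. For conformal blocks this is due to Zamolodchikov [Z1, Z2]; for arbitrary graphs see [CCY]. Comparing such residues is the approach to the AGT relation taken in [Po, FL, HJS], and residue formulas for sums over Young diagrams are given in [SB]. For general $\Gamma$ this approach meets two obstacles.

First, there is no sum over fixed points. We derive the residues from the local structure of the Uhlenbeck space and of the matter bundle near a torus-invariant curve.

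Second, the residues do not determine the series. We add the condition that $\hbar$ times the logarithm has no poles at $\varepsilon_1\varepsilon_2=0$, and call the resulting series *admissible*. By homogeneity, the first discrepancy between two admissible series is a quadratic form divided by $\hbar$. This is exactly the freedom in (1.3). The same argument shows that any other prescription giving an admissible series leads to the same answer.

**Discussion.** Equality (1.3) is an identity of formal power series. The series $u_e$ and $g$ are unique and are determined order by order, but we have no closed formula for them. We do not interpret $\mathcal Z$ itself in terms of the $q$-deformed Virasoro algebra.

**Plan of the paper.**

In Section 2 we introduce admissible series and prove their rigidity.

In Section 3 we show that conformal blocks are admissible.

In Section 4 we construct the matter bundle, its factorization and its orientation.

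In Section 5 we find the poles and residues of $\mathcal Z$.

In Section 6 we deduce (1.3) and the recursion.

Appendices A and B contain the local analysis used in Section 5.

## 2 Admissible series

### 2.1 Definitions

Let $\Gamma$ be a connected graph with trivalent vertices. Loops, multiple edges and legs are allowed, and "edge" always means internal edge. Fix a cyclic order at each vertex. We call $a_e$ a *Coulomb parameter* if $e$ is an edge, and a *mass* if $e$ is a leg. Write $\varepsilon_{k,l}=k\varepsilon_1+l\varepsilon_2$. For $m,n\ge1$ put
$$P_{m,n}(a,a')=\prod_{k=\frac{1-m}2}^{\frac{m-1}2}\ \prod_{l=\frac{1-n}2}^{\frac{n-1}2}(a+a'+\varepsilon_{k,l})(a-a'+\varepsilon_{k,l}).$$
If $e$ joins two different vertices $(e,e_1,e_2)$ and $(e,e_3,e_4)$, put
$$N_{e,m,n}=P_{m,n}(a_{e_1},a_{e_2})\,P_{m,n}(a_{e_3},a_{e_4}).$$
If $e$ is a loop at a vertex $(e,e,e_1)$, put
$$N_{e,m,n}=P_{m,n}\big(a_{e_1},\tfrac12\varepsilon_{m,n}\big)\,P_{m,n}\big(a_{e_1},\tfrac12\varepsilon_{m,-n}\big)=\prod_{k=1-m}^m\prod_{l=1-n}^n\big(a_{e_1}+\varepsilon_{k,l}-\tfrac12\varepsilon\big).$$
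Let $\prod'$ denote the product over $1-m\le k\le m$ and $1-n\le l\le n$ with $(k,l)\ne(0,0)$. The function
$$R_{e,m,n}=N_{e,m,n}\Big/{\prod}'\varepsilon_{k,l}$$
is homogeneous of degree one.

**Definition 2.1.** Let $Z=\sum_dZ_dz^d$ with $Z_0=1$. Suppose that the $Z_d$ are rational functions of the parameters, homogeneous of degree zero, and even in each Coulomb parameter and each mass. We call $Z$ *admissible* if the following conditions hold.

**(A1)** The denominator of $Z_d$ is a product of powers of $\varepsilon_1,\varepsilon_2$ and of distinct forms $\varepsilon_{m,n}\pm2a_e$, where $e$ is an edge and $m,n\ge1$.

**(A2)** For every edge $e$ and all $m,n\ge1$,
$$(\varepsilon_{m,n}-2a_e)Z\,\big|_{2a_e=\varepsilon_{m,n}}=z_e^{mn}R_{e,m,n}\,Z\big|_{2a_e=\varepsilon_{m,-n}}.$$

**(A3)** The coefficients of $\hbar\log Z$ have no poles along $\varepsilon_1=0$ or $\varepsilon_2=0$.

**Definition 2.2.** A *reparametrization* is a transformation
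$$Z(z)\mapsto\exp\Big(\frac{g(z)}\hbar+\sum_e\Delta_eu_e(z)\Big)\,Z\big(z_ee^{u_e(z)}\big),$$
where the sum is over the edges. Here $u_e$ and $g$ are power series without constant term. The coefficients of $u_e$ are numbers. Those of $g$ are quadratic forms in $\varepsilon_1$, $\varepsilon_2$ and the masses, even in each mass.

### 2.2 Rigidity

**Theorem 2.3.** *Reparametrizations preserve admissibility. Any two admissible series differ by a unique reparametrization.*

*Proof.* Reparametrizations form a group, and they clearly preserve (A1) and (A3). The value of $\Delta_e$ at $2a_e=\varepsilon_{m,-n}$ exceeds its value at $2a_e=\varepsilon_{m,n}$ by $mn$. Hence they preserve (A2).

Let $Z,Z'$ be admissible series which agree for $|d|<N$, and take $|d|=N$. By (A2) and evenness, $Z_d-Z'_d$ has no poles in the Coulomb parameters. This difference also equals $(\log Z)_d-(\log Z')_d$. By (A3), $\hbar(Z_d-Z'_d)$ is therefore a polynomial. It is a quadratic form, even in every $a_e$, so there is a unique expression
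$$Z_d-Z'_d=\frac{g_d}\hbar+\sum_eu_{e,d}\Delta_e$$
with $g_d$ and $u_{e,d}$ as in Definition 2.2.

The reparametrization with $g=\sum_{|d|=N}g_dz^d$ and $u_e=\sum_{|d|=N}u_{e,d}z^d$ adds exactly this expression to $Z'_d$, and it does not change lower coefficients. Existence follows by induction on $N$. The same computation shows that a nontrivial reparametrization changes every series, which gives uniqueness. ∎

### 2.3 Conformal limit

Now let the coefficients of $\mathcal Z$ be germs of holomorphic functions at the origin, divided by denominators as in (A1). Such a germ is a sum of homogeneous rational functions, with degrees bounded below. We call $\mathcal Z$ *preadmissible* if

- $\mathcal Z_0=1$, and $\mathcal Z$ is even in every $a_e$;
- (A3) holds;
- (A2) holds with $R_{e,m,n}$ replaced by $R_{e,m,n}+(\text{terms of degree}\ge2)$.

**Proposition 2.4.** *Let $\mathcal Z$ be preadmissible. Then the terms of negative degree in $\log\mathcal Z$ do not depend on the Coulomb parameters or the masses. The exponential of the degree zero part of $\log\mathcal Z$ is admissible.*

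*Proof.* Assume the first claim for $|d|<N$. Divide $\mathcal Z$ by the exponential of the terms of negative degree in $\sum_{|d|<N}(\log\mathcal Z)_dz^d$. The quotient $\mathcal Z'$ is preadmissible, and $\mathcal Z'_d$ has only terms of nonnegative degree for $|d|<N$.

Take $|d|=N$. The terms of negative degree in $\mathcal Z'_d$ and in $(\log\mathcal Z)_d$ coincide. The residues of $\mathcal Z'_d$ have degree at least one, so these terms have no poles in the Coulomb parameters. By (A3), multiplication by $\hbar$ turns them into polynomials of degree at most one. Being even, they do not involve any $a_e$. This proves the first claim.

Remove all terms of negative degree from $\log\mathcal Z$ in this way. Taking the lowest homogeneous component in (A1)–(A3) gives the second claim. ∎

## 3 Conformal blocks

### 3.1 Definition

Let $M(\Delta)$ be the Verma module over the Virasoro algebra with central charge $c$ and highest vector $v$. Mark the points $0,1,\infty$ on $\mathbb P^1$. At these points take the local coordinates $w_1=w$, $w_2=1-1/w$ and $w_3=1/(1-w)$, which are cyclically symmetric.

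A vector field regular away from the marked points acts on $M(\Delta_1)\otimes M(\Delta_2)\otimes M(\Delta_3)$ through its three expansions, by $-w_i^{k+1}\partial_{w_i}\mapsto L_k^{(i)}$. Such fields form a complement to $\bigoplus_iw_i\mathbb C[[w_i]]\partial_{w_i}$. Hence there is a unique invariant functional $\psi$ with $\psi(v\otimes v\otimes v)=1$. Its values on PBW monomials are polynomials in $c$ and the $\Delta_i$.

Let $\Omega_N(\Delta)\in M(\Delta)\otimes M(\Delta)$ be the inverse of the Shapovalov form at level $N$. Assign $\psi$ to each vertex of $\Gamma$, the vector $v$ to each leg, and $\sum_N(\pm q_e)^N\Omega_N(\Delta_e)$ to each edge. We take the minus sign for loops and the plus sign otherwise. The *conformal block* $\mathcal B(q)$ is the full contraction, with $c$ and $\Delta_e$ given by (1.2).

**Theorem 3.1.** *The series $\mathcal B$ is admissible.*

Homogeneity and evenness are immediate from (1.2). The next two subsections verify (A1)–(A3).

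### 3.2 Residues

We use the following known facts, for generic $c$. Let $\Delta_{m,n}$ be the value of $\Delta$ at $2a=\varepsilon_{m,n}$, and let $p$ be the partition function.

(i) The Shapovalov determinant at level $N$ is a nonzero number times $\prod_{m,n}(\Delta-\Delta_{m,n})^{p(N-mn)}$. The module $M(\Delta_{m,n})$ has a singular vector $\chi=(L_{-1}^{mn}+\cdots)v$, which generates a copy of $M(\Delta_{m,n}+mn)$ [FF].

(ii) For $\Delta_1=\Delta_{m,n}$ we have $\psi(\chi\otimes v\otimes v)=(-\hbar)^{-mn}P_{m,n}(a_2,a_3)$ [FF].

(iii) Define $\chi\in M(\Delta)$ by the same formula for all $\Delta$. By a formula of Zamolodchikov, proved in [Ya],
$$\langle\chi,\chi\rangle=\hbar^{-2mn}(\varepsilon_{m,n}-2a){\prod}'\varepsilon_{k,l}+O\big((\varepsilon_{m,n}-2a)^2\big).$$

By (i), the corank of the Shapovalov form at $\Delta_{m,n}$ equals the order of vanishing of its determinant. So $\Omega_N$ has simple poles, and (A1) holds.

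The residue of $\Omega_N$ is the inverse of the derivative of the form, restricted to the kernel. This restriction is a contravariant form on $M(\Delta_{m,n}+mn)$, and it is normalized by (iii). Therefore
$$(\varepsilon_{m,n}-2a)\,\Omega_N\big|_{2a=\varepsilon_{m,n}}=\frac{\hbar^{2mn}}{\prod'\varepsilon_{k,l}}\,\Omega_{N-mn}(\Delta_{m,n}+mn).$$

The restriction of $\psi$ to the submodule is again invariant. Hence it is the normalized functional multiplied by the number in (ii). Apply this at the two ends of $e$ in turn. If $e$ is not a loop, we get the factor $\hbar^{-2mn}N_{e,m,n}$. For a loop we get
$$\hbar^{-2mn}P_{m,n}\big(\tfrac12\varepsilon_{m,n},a_{e_1}\big)P_{m,n}\big(a_{e_1},\tfrac12\varepsilon_{m,-n}\big)=(-1)^{mn}\hbar^{-2mn}N_{e,m,n},$$
and the sign cancels against that of $(-q_e)^{mn}$. This proves (A2).

### 3.3 The logarithm

Condition (A3) is a formal version of the exponentiation of conformal blocks; compare [BDK] for four points. We prove it by bosonization.

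Let $F_a$ be the Fock module over the algebra $[\alpha_k,\alpha_l]=-\frac12k\hbar\,\delta_{k+l,0}$, with $\alpha_0=a$. The formula
$$\hbar L_n=-\sum_k{:}\alpha_k\alpha_{n-k}{:}+n\varepsilon\alpha_n+\tfrac14\varepsilon^2\delta_{n,0}$$
identifies both $F_a$ and $F_{-a}$ with $M(\Delta)$ over the field of rational functions. The Shapovalov form becomes the pairing of $F_a$ with $F_{-a}$ for which $\alpha_n$ is adjoint to $-\alpha_{-n}$.

Define a series $\Phi$ in variables $p_{i,n}$, where $i=1,2,3$ and $n\ge1$, by
$$e^{\Phi/\hbar}=\psi\Big(\exp\Big(\hbar^{-1}\sum p_{i,n}\alpha_{-n}^{(i)}\Big)\,v\otimes v\otimes v\Big).$$
On this function $\alpha_{-n}^{(i)}$ acts as $\hbar\partial_{i,n}$ and $\alpha_n^{(i)}$ acts as $-np_{i,n}/2$.

**Lemma 3.2.** *The coefficients of $\Phi$ have no poles along $\varepsilon_1\varepsilon_2=0$.*

*Proof.* Let $n\ge1$. By invariance, $\psi\circ L_{-n}^{(i)}$ is a linear combination, with numerical coefficients, of the $\psi\circ L_k^{(j)}$ with $k\ge0$. In terms of $\Phi$ this reads
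$$(2a_i+n\varepsilon)\partial_{i,n}\Phi+\sum_{k=1}^{n-1}\big(\partial_{i,k}\Phi\,\partial_{i,n-k}\Phi+\hbar\,\partial_{i,k}\partial_{i,n-k}\Phi\big)-\sum_{k\ge1}kp_{i,k}\partial_{i,n+k}\Phi=Y_{i,n}.$$
Here $Y_{i,n}$ is a combination of monomials in the variables $p$ and of terms $p_{j,l+k}\partial_{j,l}\Phi$ with $k\ge0$. Its coefficients are polynomials in the parameters.

Grade the series by triples $r=(r_1,r_2,r_3)$, where $p_{i,n}$ contributes $n$ to $r_i$. Multiply the equation by $np_{i,n}$, sum over $n$, and take a component with $r_i>0$. We obtain
$$(2a_ir_i+X)\Phi_r=(\text{a polynomial expression in the parameters and the }\Phi_{r'}\text{ with }|r'|<|r|).$$
Here $X$ is a finite matrix with entries in $\mathbb C[\varepsilon_1,\varepsilon_2]$. The determinant of $2a_ir_i+X$ has constant leading coefficient in $a_i$, so it is divisible by neither $\varepsilon_1$ nor $\varepsilon_2$. The lemma follows by induction on $|r|$. ∎

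Use $F_{a_e}$ and $F_{-a_e}$ at the two half-edges $h,h'$ of an edge $e$. Then
$$\mathcal B=\exp\Big(\hbar\sum_e\sum_{n\ge1}\frac{2(\pm q_e)^n}n\,\partial_{h,n}\partial_{h',n}\Big)\exp\Big(\hbar^{-1}\sum_v\Phi_v\Big)\Big|_{p=0}.$$
By Wick's theorem, each coefficient of $\log\mathcal B$ is a finite sum over connected Feynman graphs. A propagator contributes $\hbar$, and a vertex contributes $\hbar^{-1}$ times a coefficient of some $\Phi_v$. A connected graph with $s$ vertices has at least $s-1$ propagators. This proves (A3), and with it Theorem 3.1.

## 4 Instanton sums

### 4.1 ADHM description

Let $W$ be a symplectic plane with basis $w_\pm$, and let $V$ be an orthogonal space of dimension $k$. Let $X_k$ be the scheme of triples $\xi=(B_1,B_2,I)$, with $B_i\in\operatorname{End}V$ self-adjoint and $I\colon W\to V$, such that
$$\mu(\xi)=[B_1,B_2]+II^*=0\in\mathfrak o(V).$$
Let $x,y$ be coordinates on $\mathbb A^2=\mathbb P^2\setminus\ell_\infty$. A point $\xi$ defines a complex in degrees $-1,0,1$:
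$$\mathcal E(\xi)=\Big[V\otimes\mathcal O(-1)\xrightarrow{\,b^*}(V\oplus V\oplus W)\otimes\mathcal O\xrightarrow{\,b\,}V\otimes\mathcal O(1)\Big],\qquad b=(y-B_2,\ B_1-x,\ I).$$
The middle term is symplectic, so $\mathcal E(\xi)$ has a skew-symmetric self-duality. Near $\ell_\infty$ it is a vector bundle, equal to $W\otimes\mathcal O$ along $\ell_\infty$. We call $\xi$ *regular* if $b$ is everywhere surjective. Equivalently, the image of $I$ generates $V$ under $B_1,B_2$.

We use the following standard facts [Do, BS, BFG].

- The group $\mathrm O(k)$ acts freely on regular data. The quotient is $\mathrm{Bun}^k$, which is smooth and connected of dimension $4k$. For a regular datum, $V=H^1(\mathcal E(\xi)(-1))$.
- The closed orbits are those of orthogonal sums of a regular datum and one-dimensional data $(p_1,p_2,0)$. Hence the Uhlenbeck space $U^k=X_k/\!/\mathrm O(k)$ is the union of the strata $\mathrm{Bun}^{k'}\times S^{k-k'}\mathbb A^2$.

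We also use *reduction*. Suppose that $V=V_1\perp V_2$, and that the component $b_1$ of $b$ with values in $V_1$ is surjective on an open subset of $\mathbb A^2$. On this subset, $\mathcal E(\xi)$ is isometric in the derived category to the complex
$$V_2\otimes\mathcal O\to\ker b_1/\operatorname{im}b_1^*\to V_2\otimes\mathcal O.$$

For $d=(d_e)$, let $X_d$, $U^d$ and $G_d$ be the products of $X_{d_e}$, $U^{d_e}$ and $\mathrm O(d_e)$. Take a copy $W_e$ of $W$ for each edge and leg. Let $\mathbb T$ be the torus whose characters are generated by $e^{\varepsilon_1/2}$, $e^{\varepsilon_2/2}$ and the $e^{a_e}$, and put $t_i=e^{\varepsilon_i}$.

The functions $x,y$ and the entries of $B_1,B_2$ have weights $\varepsilon_1,\varepsilon_2$. The vectors $w_\pm\in W_e$ have weights $\pm a_e$, and the entries of $Iw_\pm$ have weights $\varepsilon/2\pm a_e$. In particular, $X_d$ and $U^d$ are cones.

### 4.2 Matter complex and factorization

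For $\xi\in X_d$, put $\mathcal E_e=\mathcal E(\xi_e)$ for an edge and $\mathcal E_e=W_e\otimes\mathcal O$ for a leg. Define
$$\mathcal M=\bigoplus_{v=(e_1,e_2,e_3)}\mathcal E_{e_1}\otimes\mathcal E_{e_2}\otimes\mathcal E_{e_3},\qquad C(\xi)=e^{\varepsilon/2}\otimes R\Gamma\big(\mathbb P^2,\mathcal M(-\ell_\infty)\big)[1].$$
Since $\mathcal M$ is trivial along $\ell_\infty$, the map $R\Gamma(\mathcal M(-2))\to R\Gamma(\mathcal M(-1))$ is an isomorphism. So Serre duality makes $C$ an equivariant perfect complex on $X_d$ with a nondegenerate symmetric form. The twist by $e^{\varepsilon/2}$ makes the form invariant. On regular data $C$ is a vector bundle, and it descends to the matter bundle $H$.

The *spectrum* of $\xi\in X_d$ is the point of $S^{|d|}\mathbb A^1$ formed by the eigenvalues of $B_1$ on all edges. Suppose that $\xi$ and $\xi'$ have disjoint spectra. There is a unique datum $\xi*\xi'$ on $V\perp V'$ whose first matrix is $B_1\oplus B_1'$, whose second matrix has diagonal blocks $B_2,B_2'$, and whose framing map is $(I,I')$. Indeed, $\mu=0$ is then a uniquely solvable Sylvester equation for the off-diagonal block.

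Conversely, a splitting of the spectrum into two disjoint parts presents a datum in this form. This is the factorization of [BFG].

**Proposition 4.1.** *There is an equivariant isometry $C(\xi*\xi')\cong C(\xi)\perp C(\xi')$, algebraic in $(\xi,\xi')$. The datum $\xi*\xi'$ is regular if and only if both factors are. On regular data these isometries are associative and commutative.*

*Proof.* Where $B_1'-x$ is invertible, the $V'$-component of $b$ is surjective. Reduction there gives exactly $\mathcal E(\xi)$, because the first matrix is block diagonal. This proves the claim on regularity.

Near $y=\infty$, both complexes are bundles with frames $w\mapsto\big((B_2-y)^{-1}Iw,\,0,\,w\big)$. In these frames the isometry is $1+O(1/y)$. So it extends to the complete vertical lines outside the spectrum of $\xi'$. Taking $V=0$, we see that $\mathcal E(\xi')$ is trivial on these lines.

Blow up the common point of the vertical lines. Let $\sigma$ be the exceptional curve and $\pi$ the projection to the $x$-line. Then $C[-1]$ is the global cohomology of $R\pi_*\mathcal M(-\sigma)$, which is supported on the spectrum. The form on $C$ is the sum of the residues of the relative Serre pairing. The contribution of a point of the spectrum depends only on $\mathcal M$ near the corresponding line. This gives the isometry.

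For regular data, the identifications of bundles used above are the only ones equal to the identity along $\sigma$. Associativity and commutativity follow. ∎

### 4.3 Orientation

Let $H$ be an orthogonal space of dimension $2r$. Identify its Clifford algebra $\mathrm{Cl}(H)$ with $\Lambda^\bullet H$. An *orientation* is one of the two elements $\gamma\in\Lambda^{2r}H$ with $\gamma^2=1$. Left multiplication by $\gamma$ maps $\Lambda^iH$ to $\Lambda^{2r-i}H$, and $\Lambda^\pm H$ are its eigenspaces on $\Lambda^rH$.

A Lagrangian subspace $L$ determines an orientation by the rule
$$\operatorname{tr}\big(\gamma s\mid\mathrm{Cl}(H)\big)=\prod_\lambda(e^\lambda-e^{-\lambda}),\tag{4.1}$$
where $s\in\mathrm{GL}(L)$ has eigenvalues $e^\lambda$. Orientations of orthogonal summands commute, and their product orients the sum.

Suppose that $d$ is supported on one edge $e$. In the notation of Section 2.1, $H$ then has the Lagrangian subbundle
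$$H^1(E_e(-1))\otimes(w_+\otimes W_{e_2}\ \oplus\ w_+\otimes W_{e_4})\quad\text{or}\quad H^1(E_e\otimes E_e(-1))\otimes w_+,\tag{4.2}$$
twisted by $e^{\varepsilon/2}$. The second formula is for a loop.

**Proposition 4.2.** *There is a unique system of orientations $\gamma_d$ of $H$ on $\mathrm{Bun}^d$ which is multiplicative under factorization and is given by (4.2) when $d$ is supported on one edge.*

*Proof.* The form trivializes $(\det C)^{\otimes2}$. Call a section of $\det C$ *flat* if its square is locally constant. The cone $X_d$ is contractible, so nonzero flat sections exist globally. The group $G_d$ acts on them through $\det C(0)$.

In the $G_d$-equivariant $K$-theory of $\mathbb P^2$ we have $[\mathcal E_e]=2[\mathcal O]-[V_e][\mathrm{pt}]$ and $[\mathrm{pt}]^2=0$. Each edge has two ends, so $[C(0)]=8\sum_e[V_e]$. The determinant of this class is trivial. Thus flat sections descend to $\mathrm{Bun}^d$, and $H$ is orientable.

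Factorization maps an open subset of a product of $|d|$ copies of $\mathrm{Bun}^1$ to $\mathrm{Bun}^d$. This subset is connected. Let $\gamma_d$ be the orientation which pulls back to the product of the orientations (4.2). Multiplicativity follows from associativity and commutativity. The subbundles (4.2) themselves factorize, so they define $\gamma_d$ whenever $d$ is supported on one edge. ∎

We also write $\gamma_d$ for the corresponding flat section on $X_d$. Put
$$M_d=H^0(\mathrm{Bun}^d,\mathrm{Cl}(H)).$$
The boundary strata of $U^d$ have dimension at most $4|d|-2$. Hence $M_d$ is a finitely generated $\mathbb C[U^d]$-module. For $s\in\mathbb T$, the coefficient of $z^d$ in (1.1) is
$$\mathcal Z_d=16^{-|d|}\operatorname{tr}(\gamma_ds\mid M_d),$$
and it is a rational function on $\mathbb T$. Only $\Lambda^{4|d|}H$ contributes to the trace, so it is also a supertrace. The connected groups $\mathrm{SL}(W_e)$ preserve $\gamma_d$, so $\mathcal Z_d$ is even in every $a_e$.

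## 5 Poles of instanton sums

In this section we prove the following statement.

**Theorem 5.1.** *The series $\mathcal Z$ is preadmissible.*

### 5.1 The logarithm

We use Okounkov's factorization lemma [Ok, Lemma 5.3.4]. Let $\mathcal G_N$ be equivariant $\mathbb Z/2$-graded coherent sheaves on the symmetric powers $S^NY$ of a variety $Y$, with $\mathcal G_0=\mathbb C$. Suppose that over pairs of disjoint cycles there are associative and commutative isomorphisms between $\mathcal G_N\boxtimes\mathcal G_{N'}$ and the pullback of $\mathcal G_{N+N'}$. The lemma states that
$$\sum_N\chi(\mathcal G_N)=\operatorname{Sym}^\bullet\chi\Big(Y,\sum_{N\ge1}\mathcal K_N\Big)$$
for some equivariant $K$-theory classes $\mathcal K_N$ on $Y$. Both sides are graded by $N$.

Take $Y=\mathbb A^1$. Let $\mathcal G_N$ be the direct image of $\bigoplus_{|d|=N}\mathrm{Cl}(H)$ under the spectrum map. We record $d$ by characters $z^d$ of an auxiliary torus, and we regard $\gamma$ as the generator of an auxiliary group $\mathbb Z/2$. Propositions 4.1 and 4.2 provide the required isomorphisms.

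The functions on $U^d$ of degree zero in $t_2$ are the symmetric functions of the eigenvalues of $B_1$ on each edge. So each $t_2$-homogeneous part of $\mathcal G_N$ is coherent, and the degrees are bounded below. A given degree in a tensor product thus involves finitely many degrees of the factors. The lemma therefore applies with Laurent series in $t_2^{1/2}$ as coefficients, and it gives
$$\log\sum_dz^d\operatorname{tr}(\gamma s\mid M_d)=\sum_{k\ge1}\frac1k\,\frac{K(z^k,\gamma^ks^k)}{1-t_1^k}.$$
Here each coefficient of $K$ in $z$ and $t_2$ is a Laurent polynomial in the remaining variables.

Consequently, the rational function $(\log\mathcal Z)_d$ has at most a simple pole along $t_1=1$. Exchanging $x$ and $y$, we obtain the same along $t_2=1$. This is (A3).

### 5.2 Fixed curves

A polar divisor of $\mathcal Z_d$ through the identity is a subtorus $S\subset\mathbb T$ of codimension one. The fixed locus $(U^d)^S$ is the zero set of the homogeneous functions whose weights are nontrivial on $S$. Suppose that this locus is the origin. Then $M_d$ is finite over the algebra generated by finitely many such functions, and $\mathcal Z_d$ has no pole along $S$.

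For given $e,m,n$, consider the function
$$f=\big(Iw_-,\ B_1^{m-1}B_2^{n-1}Iw_-\big)$$
on $U^{d_e}$. Its weight is $\varepsilon_{m,n}-2a_e$.

**Lemma 5.2.** *Let $S$ be different from $\{\varepsilon_1=0\}$ and $\{\varepsilon_2=0\}$, and let $(U^d)^S\ne\{0\}$. Then $S=\{\pm2a_e=\varepsilon_{m,n}\}$ for an edge $e$ and integers $m,n\ge1$ with $mn\le d_e$. For the plus sign, $f$ is a bijection from $(U^d)^S$ to $\mathbb C$.*

*Proof.* The zero-cycles of a fixed point are supported at $0\in\mathbb A^2$. So a fixed point other than the origin has a nontrivial bundle on some edge $e$. Let $(V,B_1,B_2,I)$ be the regular datum of this bundle.

Suppose that the equation of $S$ does not involve $a_e$. Then $S$ contains the maximal torus of $\mathrm{SL}(W_e)$. The bundle splits into two framed line bundles and is trivial, which is a contradiction.

Hence the equation of $S$ involves $a_e$. The functions $(Iw_\pm,B_{i_1}\cdots B_{i_r}Iw_\pm)$ have weights $\varepsilon_{m,n}\pm a_e\pm a_e$ with $m,n\ge1$. Those with opposite signs vanish at our point. By regularity, some other one does not. Thus $S=\{\pm2a_e=\varepsilon_{m,n}\}$.

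Take the plus sign. A nonzero value can occur only for the pair $(w_-,w_-)$ and a word of bidegree $(m-1,n-1)$. So $Iw_+$ is orthogonal to $V$, and hence it is zero. Then $II^*=0$, the operators $B_1,B_2$ commute, and $V$ is a quotient of $\mathbb C[x,y]$.

The scalar product of two polynomials is $f$ times the coefficient of $x^{m-1}y^{n-1}$ in their product. By nondegeneracy, $V=\mathbb C[x,y]/(x^m,y^n)$. Conversely, each $f\ne0$ gives one such datum. ∎

From now on $S=\{2a_e=\varepsilon_{m,n}\}$. Let $o\in U^d$ be the fixed point with $f=1$, and let $E$ be its bundle. On $S$ we have
$$\operatorname{ch}H^1(E(-1))=e^{-a_e}\sum_{i=0}^{m-1}\sum_{j=0}^{n-1}t_1^it_2^j.\tag{5.1}$$

For any equivariant framed bundle $F$, the space $H^1(F(-1))$ is the cokernel of the injection of $H^0(\mathbb A^2,F)$ into the polar parts along $\ell_\infty$. Therefore
$$\operatorname{ch}H^1(F(-1))=\frac{\operatorname{ch}F|_{\ell_\infty}-\operatorname{ch}F|_0}{(1-t_1)(1-t_2)}.$$
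For $F=E$ this shows that the fibre $E|_0$ has weights $\pm\frac12\varepsilon_{m,-n}$. For $F=E\otimes E$ it gives the tangent space $T=T_E\mathrm{Bun}^{mn}$:
$$\operatorname{ch}T=\frac{(t_1^m-t_1^{-m})(t_2^n-t_2^{-n})}{(1-t_1)(1-t_2)},\qquad\operatorname{ch}T^*=\sum_{k=1-m}^m\sum_{l=1-n}^ne^{\varepsilon_{k,l}}.\tag{5.2}$$
In particular, $T$ has exactly one $S$-invariant direction.

Let $(H_0,\gamma_0)$ be the oriented fibre of the matter bundle for the collection with $E$ on $e$ and trivial bundles elsewhere. By (5.1) and (5.2), the weights $\lambda$ of its Lagrangian (4.2) are the $4mn$ linear factors of $N_{e,m,n}$.

### 5.3 Residues

Let $d'$ be obtained from $d$ by subtracting $mn$ from $d_e$. Let $S$ act on $U^{d'}$ and $M_{d'}$ with $W_e$ replaced by $E|_0$. This amounts to the substitution $2a_e=\varepsilon_{m,-n}$.

**Proposition 5.3.** *The completion of $U^d$ at $o$ is $S$-equivariantly isomorphic to the completion of $U^{d'}\times T$ at the origin, in such a way that $f-1$ is the invariant coordinate on $T$. This isomorphism identifies the completion of $M_d$ with that of $M_{d'}\otimes\mathrm{Cl}(H_0)\otimes\mathbb C[T]$, and it identifies $\gamma_d$ with $\gamma_{d'}\gamma_0$.*

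The proof occupies Appendices A and B.

**Proposition 5.4.** *The pole of $\mathcal Z_d$ along $S$ is at most simple, and*
$$(\varepsilon_{m,n}-2a_e)\mathcal Z_d\big|_S=\frac{\prod_\lambda\sinh\lambda}{\prod'(e^{\varepsilon_{k,l}}-1)}\ \mathcal Z_{d'}\big|_{2a_e=\varepsilon_{m,-n}}.$$

*Proof.* For a sequence $h=(h_i)$ of homogeneous functions put $D(h)=\prod_i(1-e^{\operatorname{wt}h_i})$. If a module $M$ has finite-dimensional Koszul homology with respect to $h$, let $\kappa(h;M)$ be the alternating trace of $\gamma s$ on this homology. Then
$$\kappa(h;M_d)=D(h)\operatorname{tr}(\gamma s\mid M_d),\qquad\kappa(h,h';M)=D(h')\,\kappa(h;M).\tag{5.3}$$

Choose $h$ with weights nontrivial on $S$ and with zero set $(U^d)^S$. By Lemma 5.2, $M_d$ is finite over the polynomial ring in $f$ and $h$. The first formula of (5.3), applied to $(f,h)$, shows that the pole is at most simple.

A finite equivariant free resolution over this polynomial ring shows that $\kappa(f,h;M_d)|_S=\kappa(f-1,h;M_d)$. The latter homology is supported at $o$. Let $T^\circ\subset T$ be the sum of the nontrivial weight spaces, and let $\widehat M$ be the completion of $M_{d'}\otimes\mathrm{Cl}(H_0)\otimes\mathbb C[T^\circ]$. Proposition 5.3 gives
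$$(1-e^{\varepsilon_{m,n}-2a_e})\operatorname{tr}(\gamma s\mid M_d)\big|_S=\kappa(h;\widehat M)/D(h).$$

By the second formula of (5.3), the right side does not change if $h$ is replaced by another sequence with nontrivial weights which cuts out the closed point. Take the coordinates on $T^\circ$, together with homogeneous functions cutting out the origin of $U^{d'}$. The weights of the latter can be chosen nontrivial, because $\{2a_e=\varepsilon_{m,-n}\}$ is not among the subtori of Lemma 5.2. The right side becomes
$$\operatorname{tr}(\gamma_{d'}s\mid M_{d'})\ \frac{\operatorname{tr}(\gamma_0s\mid\mathrm{Cl}(H_0))}{\prod'(1-e^{\varepsilon_{k,l}})}.$$
It remains to apply (4.1) and to note that $\prod'$ has an odd number of factors. ∎

*Proof of Theorem 5.1.* Evenness was shown in Section 4.3, and (A3) in Section 5.1. Lemma 5.2 and Proposition 5.4 give the denominators in (A1). The fraction in Proposition 5.4 equals $R_{e,m,n}$ plus terms of degree at least two, which is the required form of (A2). ∎

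## 6 The relation

**Theorem 6.1.** *Let $\Gamma$ be any connected trivalent graph.*

1. *The terms of negative degree in $\log\mathcal Z$ depend only on $z$, $\varepsilon_1$ and $\varepsilon_2$. Denote the degree zero part of $\log\mathcal Z$ by $\log Z$.*
2. *There are unique series $u_e$ and $g$ as in Definition 2.2 such that*
$$Z(z)=e^{g(z)/\hbar}\prod_e(q_e/z_e)^{\Delta_e}\ \mathcal B(q),\qquad q_e=z_ee^{u_e(z)}.$$
*These series are defined over $\mathbb Q$.*

*Proof.* By Theorem 5.1 and Proposition 2.4, the first claim holds and $Z$ is admissible. By Theorem 3.1, $\mathcal B$ is admissible. Now apply Theorem 2.3. Both series are defined over $\mathbb Q$, and hence so is the reparametrization. ∎

The relation can also be stated as an equality of canonical normal forms. Consider rational functions whose denominators are products of linear forms, each involving at most one Coulomb parameter. Let $\operatorname{Pol}$ be the operation of discarding the polar part in each Coulomb parameter in turn.

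**Corollary 6.2.** *There is a unique admissible series $\mathcal H$ with $\operatorname{Pol}\log\mathcal H=0$. Both $Z$ and $\mathcal B$ are reparametrizations of $\mathcal H$. Its coefficients are computed recursively from this condition and (A2).*

*Proof.* Division by a polynomial monic in $a_e$ creates no poles along $\varepsilon_1\varepsilon_2=0$. So for an admissible series, $\hbar\operatorname{Pol}(\log Z)_d$ is an even quadratic form. These forms can be removed order by order, as in the proof of Theorem 2.3. This gives existence.

Condition (A2) expresses all polar parts of $\mathcal H_d$ through lower coefficients. The condition $\operatorname{Pol}\log\mathcal H=0$ does the same for $\operatorname{Pol}\mathcal H_d$. Together they determine $\mathcal H_d$. ∎

**Remark 6.3.** For the sphere with four punctures, the condition says that $\mathcal H\to1$ as $\Delta\to\infty$. Thus $\mathcal H$ is the function in Zamolodchikov's elliptic recursion [Z2], and its variable is 16 times the nome. Recursions in the internal weights for chains and cycles were found in [CCY]. Corollary 6.2 provides one for every graph.

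## A Local structure of the ADHM space

We keep the notation of Section 5.3. Let $\xi^0$ be the datum of $E$, on a space $V^0$, and write $V_e=V^0\perp V'$. The point $\xi_*=\xi^0\perp0$ of $X_d$ lies over $o$. It has a closed orbit and stabilizer $G_{d'}$.

The torus $S$ acts on $V^0=e^{\varepsilon/2}\otimes H^1(E(-1))$. With this action, the reductive group $K=S\times G_{d'}$ fixes $\xi_*$. Intersect $X_d$ with a $K$-stable affine subspace through $\xi_*$ complementary to the tangent space of the orbit.

Let $(A,\mathfrak m)$ be the completed local ring of this slice, and put $A_j=A/\mathfrak m^j$. Let $A'$ be the completed local ring of $X_{d'}$ at zero, with $E|_0$ as the framing space on $e$.

**Lemma A.1.** *There is a $K$-equivariant isomorphism $A\cong A'[[T^*]]$ in which $f-1$ is the invariant coordinate on $T$. Under it, the complexes $\mathcal E$ coming from $X_d$ and from $X_{d'}$ are equivariantly isometric on $\mathbb A^2\times\operatorname{Spec}A_j$, for every edge and every $j$.*

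*Proof.* Nothing changes on the other edges, so we consider only $e$. Every inductive choice below is a solution of a system of linear equations. It can therefore be made $K$-equivariant.

*Step 1: reduction.* The torus $S$ contracts $\mathbb A^2$. Hence there is an equivariant trivialization $E|_{\mathbb A^2}\cong E|_0\otimes\mathcal O$ which is the identity at $0$. Its determinant is constant, so it is symplectic.

Over $A_j$, the $V^0$-component of $b$ is surjective on $\mathbb A^2$. Reduce by it. Since $\mathbb A^2$ is affine, the symplectic trivialization of the new middle term extends successively to all $A_j$. We get a map
$$\tilde b\colon(V'\oplus V'\oplus E|_0)\otimes\mathcal O\to V'\otimes\mathcal O,\qquad\tilde b\,\tilde b^*=0,\qquad\tilde b\equiv(y,-x,0)\bmod\mathfrak m.$$

*Step 2: normal form.* We claim that gauge transformations with values in $\mathrm{GL}(V')\times\mathrm{Sp}(V'\oplus V'\oplus E|_0)$ bring $\tilde b$ to the form $(y-B_2',B_1'-x,I')$. Here $B_i'$ and $I'$ are independent of $x,y$, and the $B_i'$ are self-adjoint.

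Suppose that this holds up to an error $(\delta_1,\delta_2,\delta_3)$ with coefficients in $\mathfrak m^j/\mathfrak m^{j+1}$. An infinitesimal gauge transformation $(X_1,X_2)$ adds $X_1(y,-x,0)+(y,-x,0)X_2$ to the error.

The block of $X_2$ from $E|_0$ to $V'\oplus V'$ changes $\delta_3$ by an arbitrary matrix with entries in the ideal $(x,y)$. Self-adjoint $X_1$, together with $X_2\in\operatorname{Sym}^2V'\otimes\mathfrak{sl}_2$, change $\delta_1,\delta_2$ by arbitrary self-adjoint matrices with entries in $(x,y)$. Absorb the constant terms of these components into $I'$ and $B_i'$. We may then assume that $\delta_3=0$ and that $\delta_1,\delta_2$ are skew-adjoint.

The equation $\tilde b\,\tilde b^*=0$ now reads
$$\mu(B_1',B_2',I')=2(x\delta_1+y\delta_2).$$
The left side is independent of $x,y$, so both sides vanish. Hence $(\delta_1,\delta_2)=X_1(y,-x)$ for some $X_1$, and the error can be removed. This proves the claim and defines an equivariant map $A'\to A$.

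*Step 3: tangent spaces.* The tangent space of the slice is the quotient of $\ker d\mu$ by the tangent space of the orbit. It has three blocks.

- The $V^0$-block is $T$.
- The $V'$-block consists of pairs of self-adjoint matrices.
- The mixed block consists of maps $V^0\oplus V^0\oplus W\to V'$ vanishing on $\operatorname{im}b^*(0)$, modulo those factoring through $b(0)$. Here $b$ is taken for $\xi^0$, so this block is $\operatorname{Hom}(E|_0,V')$.

To first order, gauge transformations do not change $\tilde b$ at $x=y=0$. So the differential of $(B_1',B_2',I')$ is the projection to the last two blocks.

Choose equivariant functions on the slice which restrict to coordinates on $T$. By (5.2), exactly one of them is $S$-invariant. We can take it to be $f-1$, since $df\ne0$ along the fixed curve. We obtain a surjection $A'[[T^*]]\to A$ which is bijective on cotangent spaces.

*Step 4: equations.* Write $A'[[T^*]]=Q/J'$ and $A=Q/J$, where $(Q,\mathfrak n)$ is a power series ring and $J'\subset J\subset\mathfrak n^2$. The cokernel of $d\mu$ at $\xi_*$ is dual to the Lie algebra $\mathfrak o(V')$ of the stabilizer. So $J$ is generated by $\dim\mathfrak o(V')$ elements.

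The ideal $J'$ is generated by the same number of linearly independent quadrics. Since $\mathfrak nJ\subset\mathfrak n^3$, these quadrics span $J/\mathfrak nJ$. By Nakayama's lemma, $J'=J$. ∎

## B Splitting of the matter complex

Let $\mathcal M,C$ and $\mathcal M',C'$ be the complexes of Section 4.2 for $d$ and for $d'$. We regard all of them over $A$ by Lemma A.1, and we omit the twist by $e^{\varepsilon/2}$.

**Lemma B.1.** *There is a $K$-equivariant isometry $C\cong C'\perp(H_0\otimes A)$ under which $\gamma_d=\gamma_{d'}\gamma_0$.*

*Proof.* *Step 1: the closed point.* At the closed point, each complex $\mathcal E$ is an orthogonal sum of a bundle and a complex supported at $0\in\mathbb A^2$. The same is therefore true of $\mathcal M$ and $\mathcal M'$. By Lemma A.1, their summands supported at $0$ are isometric. The bundle summand of $\mathcal M$ contributes $H_0$ to $C$. That of $\mathcal M'$ is trivial and contributes nothing to $C'$. Thus
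$$C(\xi_*)=C'(0)\perp H_0.\tag{B.1}$$
Denote the embedding of the first summand by $\varphi_0$.

*Step 2: lifting to $A_j$.* Over $A_j$, the complexes $\mathcal M$ and $\mathcal M'$ agree on $\mathbb A^2$ and are bundles away from $0$. Put $L=R\Gamma_{\{0\}}(\mathcal M)[1]$ and $G=R\Gamma(\mathbb A^2,\mathcal M)[1]$. There are natural maps
$$L\xrightarrow{\,i\,}C\xrightarrow{\,r\,}G,\qquad L\xrightarrow{\,i'}C'\xrightarrow{\,r'}G,\qquad ri=r'i'.$$

The cone of $i'$ is $R\Gamma(\mathbb P^2\setminus0,\mathcal M'(-1))[1]$. At the closed point it has cohomology only in degree zero, because $\mathcal O(-1)$ has only $H^1$ on $\mathbb P^2\setminus0$. As $A_j$ is Artinian, this cone is a free module $F$ in degree zero.

The cone of $r$ is given by the polar parts along $\ell_\infty$. They are filtered by sums of the sheaves $\mathcal O_{\ell_\infty}(k)$ with $k\ge0$. So this cone lies in degree $-1$, and $H^1(r)$ is injective.

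The obstruction to factoring $i$ through $i'$ is the composition $F[-1]\to L\to C$. Since $F$ is free, it is a homomorphism $F\to H^1(C)$. Its composition with $H^1(r)$ vanishes, because $ri=r'i'$. Hence the obstruction is zero, and $i=\varphi i'$ for some $\varphi\colon C'\to C$ over $A_j$. At the closed point $i'$ is a split surjection and $i=\varphi_0i'$. Therefore $\varphi$ lifts $\varphi_0$.

*Step 3: passing to $A$.* The lifts of $\varphi_0$ to the derived category over $A_j$ form a nonempty finite-dimensional affine space. The $K$-invariant lifts form one too, since $K$ is reductive. An inverse system of such spaces has a nonempty limit. As the complexes are perfect, we get a $K$-invariant lift $\varphi$ over $A$.

Write $\varphi^*\varphi=1+X$, where $X$ vanishes at the closed point. On a minimal model of $C'$ the entries of $X$ lie in $\mathfrak m$, so $(1+X)^{-1/2}$ converges. Then $\varphi(1+X)^{-1/2}$ is an invariant isometric embedding.

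Its orthogonal complement is a perfect complex with fibre $H_0$, and hence a free module. Lift $H_0$ to this module equivariantly, and correct the lift by a square root in the same way. This identifies the complement with $H_0\otimes A$.

*Step 4: orientations.* The sections $\gamma_d$ and $\gamma_{d'}\gamma_0$ are flat. Their ratio is therefore a constant, which can be computed from (B.1).

Replace the zero datum in $X_{d'}$ by the scalar datum $\xi_p=(p_1,p_2,0)$, where $p\in\mathbb A^2$. As in Step 1, we have $C(\xi^0\perp\xi_p)=C'(\xi_p)\perp H_0$. This decomposition depends algebraically on $p$ and on a finite jet at $p$ of a symplectic trivialization of $E$. These choices form a connected family, so the ratio does not depend on them.

For $p_1\ne0$ we have $\xi^0\perp\xi_p=\xi^0*\xi_p$. If $E$ is trivialized along vertical lines, the decomposition is that of Proposition 4.1. The datum $\xi_p$ is a limit of regular data, obtained by contracting any regular datum to $p$. By Proposition 4.2 and continuity, the ratio is $1$. ∎

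*Proof of Proposition 5.3.* By Luna's slice theorem [Lu], the completed local ring of $U^d$ at $o$ is $A^{G_{d'}}$. The $G_{d'}$-finite vectors in $A$ form the coordinate ring of the slice after base change to this completion. The same holds for $A'[[T^*]]$ and $U^{d'}\times T$. The isomorphisms of Lemmas A.1 and B.1 are equivariant, so they are defined over these subrings. Taking invariants gives the first claim.

The nonregular locus is the support of the cokernels of the maps $b$, which are finite modules over the base. By Lemma A.1, their Fitting ideals for $d$ and $d'$ agree over every $A_j$, and hence over $A$. So the regular loci correspond.

Restrict Lemma B.1 to the regular locus and descend along the free action of $G_{d'}$. This identifies the oriented bundle $H$ for $d$ with the orthogonal sum of $H_0$ and the oriented bundle $H$ for $d'$. Now take sections of the Clifford bundles. This operation commutes with the flat base change to the completion, and the second claim follows. ∎
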